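\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbf p}
\newcommand{\m}{\mathbf m}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathbf e}
\newcommand{\sol}{\mathsf R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} (#2.)}

\title{Chaotic scattering of two slow solitons for the $1d$ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

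\begin{document}

\begin{abstract}
We study the collision at small speed $v$ of two stable solitons of nearly equal mass for one-dimensional nonlinear Schr\"odinger equations, without any symmetry assumption. The nonlinearity enters through one number $a$, which equals $1$ for the cubic equation. We prove that the scattering is chaotic for every $a>1$ outside a discrete set, provided that the difference of the frequencies exceeds an explicit multiple of $v$. For any positive integers $m_1,\dots,m_N$ there is a window of initial phases for which, if $v$ is small, the solitons collide exactly $N+1$ times, their relative phase makes $m_1,\dots,m_N$ turns between the collisions, and they then separate. In each window, the limiting ratio of the outgoing speed to the incoming speed takes every positive value. The windows accumulate on a Cantor set. The solutions are described from $t=-\infty$ up to a time $v^{-1-\sigma}$, long after the last collision. The result applies to the focusing cubic-quintic equation and gives a rigorous form to the fractal scattering observed numerically by Zhu and Yang.
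\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}
iu_t+u_{xx}+f(u)=0,\qquad f(u)=F'(|u|^2)u,\qquad (t,x)\in\R^2,
\end{equation}
where $F\in C^1([0,\infty))$ is real and
\begin{equation}\tag{H1}
F(0)=F'(0)=0,\qquad f \text{ is of class $C^3$ as a map of }\R^2.
\end{equation}
Polynomials $F$ with $F(0)=F'(0)=0$ are allowed, and so are the powers $f(u)=|u|^{p-1}u$ with $p\ge3$. The equation is locally well posed in $H^1(\R)$, and it conserves the energy, the mass and the momentum
\[
E(u)=\frac12\int|u_x|^2-F(|u|^2),\qquad Q(u)=\frac12\int|u|^2,\qquad P(u)=\frac12\operatorname{Im}\int\bar uu_x .
\]
By \cite{BL}, the equation $\phi''-\omega\phi+f(\phi)=0$, $\omega>0$, has a unique positive even solution $\phi_\omega\in H^1$ if
\begin{equation}\tag{H2}
\omega s-F(s)\text{ has a smallest positive zero $s_0$, and }F'(s_0)>\omega .
\end{equation}
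This condition is open in $\omega$. We put $q(\omega)=Q(\phi_\omega)$ and assume the stability condition of \cite{GSS},
\begin{equation}\tag{H3}
q'(\omega)>0 .
\end{equation}
The number that governs slow collisions is
\[
a=\frac{q(\omega)}{2\omega q'(\omega)} .
\]
For the power $p<5$ one has $a=(p-1)/(5-p)$, so $a=1$ in the integrable case $p=3$. For the cubic-quintic nonlinearity $|u|^2u+b|u|^4u$ with $b>0$, the mass is a multiple of $\arctan\varkappa$, where $\varkappa=4\sqrt{b\omega/3}$. Then $a=(\varkappa+\varkappa^{-1})\arctan\varkappa$, which increases from $1$ to $\infty$ with $\omega$.

Moutinho \cite{Mou} proved that two solitons with the same mass and opposite phases, colliding at a small speed $v$, come out unchanged up to shifts and an error $O(v^k)$, for every $k$. These solutions are odd in $x$, so the solitons cannot exchange mass. He remarks that a different behavior is expected when the masses differ slightly. We show that the collision can then be chaotic.

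A rescaling of $t$, $x$ and $F$ leaves $a$ unchanged, so from now on (H2) and (H3) hold at $\omega=1$. We write $\phi=\phi_1$ and $A=\lim_{x\to\infty}e^x\phi(x)>0$. For $\p=(\gamma,x_0,\omega,\xi)$ let
\[
\sol(\p)(x)=e^{i\gamma+i\xi(x-x_0)}\phi_\omega(x-x_0).
\]
This is a soliton of velocity $2\xi$ when $\p$ follows the vector field $X(\p)=(\omega+\xi^2,2\xi,0,0)$. Given $v>0$ small and $\mu,\theta_0\in\R$, put
\[
L=\ln\frac{8A^2}{q(1)v^2},
\]
and let $\p_j^-(t)$, $j=1,2$, be the integral curves of $X$ with
\[
\p_j^-(0)=\Big((-1)^j\frac{\theta_0}2,\ (-1)^j\frac L2,\ 1+(-1)^j\frac{\mu v}2,\ -(-1)^j\frac v4\Big).
\]
The two solitons approach each other with relative speed $v$, and their frequencies differ by $\mu v$. Throughout the paper, $u$ is an $H^1$ solution of \eqref{NLS} such that, for some $c>0$,
\begin{equation}\label{incoming}
\|u(t)-\sol(\p^-_1(t))-\sol(\p^-_2(t))\|_{H^1}=O(e^{-c|t|})\quad\text{as }t\to-\infty .
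\end{equation}
Such a solution exists for any two solitons with distinct velocities whose frequencies satisfy (H2) and (H3); see \cite{MM06} and \cite[Section 1.3]{CF}. Growth conditions on $F$ play no role here, since $F$ may be modified for large arguments. We shall not need uniqueness.

\begin{definition}
The solution $u$ \emph{keeps the two-soliton form up to $t_*$} if it exists on $(-\infty,t_*]$ and satisfies there
\[
u(t)=\sol(\p_1(t))+\sol(\p_2(t))+r(t),\qquad \|r(t)\|_{H^1}\le v^{5/4},\qquad x_2(t)-x_1(t)\ge L/2,
\]
where the $C^1$ parameters $\p_j=(\gamma_j,x_j,\omega_j,\xi_j)$ are fixed by the orthogonality conditions \eqref{orth}. Let $\Theta=\gamma_2-\gamma_1$, and let $t_1<t_2<\cdots$ be the times at which the masses are equal, that is, $\omega_1=\omega_2$. The number of \emph{turns} between $t_l$ and $t_{l+1}$ is
\[
\big|\lfloor\Theta(t_{l+1})/2\pi\rfloor-\lfloor\Theta(t_l)/2\pi\rfloor\big| .
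\]
A \emph{collision} is a maximal group of consecutive times $t_l$ with no turn between them.
\end{definition}

The statements involve a set $\mathcal A\subset[1,\infty)$, defined in Section \ref{s:collapse}. It does not depend on $F$, it has no finite accumulation point, and $\mathcal A\cap[1,\frac94]=\{1\}$. Our main result is the following.

\begin{theorem}\label{main}
Assume \textup{(H1)--(H3)}, $a>1$, $a\notin\mathcal A$ and $\mu^2>a$. To every finite sequence $\m=(m_1,\dots,m_N)$ of positive integers, $N\ge0$, there corresponds a nonempty open interval $I_\m$ of phases and a continuous function $V_+$ from $I_\m$ \emph{onto} $(0,\infty)$. They depend only on $a$ and $\mu$, the intervals are pairwise disjoint modulo $2\pi$, and the following holds.
\begin{enumerate}
\item[(i)] For each compact $I\subset I_\m$ there are $\sigma,v_0>0$ such that, if $0<v<v_0$ and $\theta_0\in I$, then $u$ keeps the two-soliton form up to $t_*=v^{-1-\sigma}$. It has exactly $N+1$ collisions before $t_*$, separated by $m_1,\dots,m_N$ turns. At time $t_*$ the solitons move apart with relative speed
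\[
2(\xi_2-\xi_1)=vV_+(\theta_0)+O(v^{5/4}).
\]
At each time $t_l$ their distance is at most $L+D_0$. Between the $i$-th collision and the next one it exceeds $L+D(m_i)$. Here $D_0$ and the function $D$ depend only on $a$ and $\mu$, and $D(m)\to\infty$ as $m\to\infty$.
\item[(ii)] There is a Cantor set of phases such that every neighborhood of each of its points contains infinitely many of the windows $I_\m$.
\item[(iii)] For each $M\ge1$ there are $c,v_0>0$ with this property. If $0<v<v_0$, $N\le c\ln\frac1v$ and $\m\in\{1,\dots,M\}^N$, then there is a phase $\theta_0$ for which $u$ keeps the two-soliton form during $N+1$ collisions, and these are separated by $m_1,\dots,m_N$ turns.
\end{enumerate}
\end{theorem}

\begin{remark}
For the focusing cubic-quintic equation the theorem applies to all frequencies outside a discrete set, and to all those with $b\omega\le3/16$. For pure powers it applies to all $p\in(3,5)$ outside a discrete set, and to all $p\in(3,\frac{49}{13}]$. The equation need not be close to an integrable one.
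\end{remark}

The link between \eqref{NLS} and the chaotic dynamics is the \emph{reduced system}
\begin{equation}\label{ode}
\ddot y=-e^{-y}\cos\theta,\qquad\ddot\theta=a\,e^{-y}\sin\theta ,
\end{equation}
where a dot denotes $d/d\tau$. Its \emph{incoming solution} is the one with
\begin{equation}\label{odein}
(y+\tau,\ \dot y+1,\ \theta-\theta_0-\mu\tau,\ \dot\theta-\mu)\to0\quad\text{as }\tau\to-\infty .
\end{equation}

\begin{theorem}\label{reduction}
Assume \textup{(H1)--(H3)}. For every $K\ge1$ there are $c,\sigma,v_0>0$ such that the following holds for $0<v<v_0$. Suppose that the incoming solution exists on $(-\infty,T]$, $T\ge0$, that $y\ge-K$ and $|\dot y|+|\dot\theta|\le K$ there, and that either
\[
\textup{(a)}\ \ T\le c\ln\tfrac1v,\qquad\text{or}\qquad\textup{(b)}\ \ T\le v^{-\sigma}\text{ and }y(\tau)\ge\tau/K-K\text{ on }[0,T].
\]
Then $u$ keeps the two-soliton form up to $T/v$ and, with $\tau=vt$,
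\begin{multline}\label{close}
|x_2-x_1-L-y|+|\Theta-\theta|+\Big|\frac{2(\xi_2-\xi_1)}v-\dot y\Big|\\
+\Big|\frac{\omega_2-\omega_1}v-\dot\theta\Big|+\Big|\frac{\partial_t(\omega_2-\omega_1)}{v^2}-\ddot\theta\Big|\le v^{1/4}.
\end{multline}
\end{theorem}

The last theorem is about identical solitons. The case $\theta_0=\pi$ is that of \cite{Mou}. For all but finitely many other phases, the speed changes at leading order.

\begin{theorem}\label{identical}
Assume \textup{(H1)--(H3)}, $a\notin\mathcal A$ and $\mu=0$. There is an analytic function $\Omega_+$ on $(0,2\pi)$, with finitely many zeros, such that $V_+=(1+\Omega_+^2/a)^{1/2}$ tends to infinity at $0$ and at $2\pi$, and the following holds. For $\theta_0$ in a compact subset of $(0,2\pi)$, some $\sigma>0$ and $v$ small, $u$ keeps the two-soliton form up to $v^{-1-\sigma}$, and at that time
\[
2(\xi_2-\xi_1)=vV_+(\theta_0)+O(v^{5/4}),\qquad\omega_2-\omega_1=v\Omega_+(\theta_0)+O(v^{5/4}).
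\]
\end{theorem}

\begin{remark}
The conditions $a>1$ and $\mu^2>a$ are both necessary for repeated collisions in \eqref{ode}; see Remark \ref{sharp}. We do not know whether Theorem \ref{main} holds for $a\in\mathcal A\setminus\{1\}$.
\end{remark}

\begin{remark}
At the final time in Theorem \ref{main}(i) the distance is of order $v^{-\sigma}$, and the interaction is exponentially small. We prove nothing about later times. The stability theorem of \cite{MMT} does not apply, because it needs the square of the relative speed to dominate the difference of the frequencies. Also, for a fixed $v$ we obtain a large but finite number of behaviors, at least a positive power of $1/v$ by (iii). The Cantor set describes the limit $v\to0$.
\end{remark}

Multi-bounce windows and fractal scattering were found numerically for the kinks of the $\phi^4$ model \cite{CSW,AOM}. They have been explained through finite-dimensional models; see \cite{Goo} and its references. For \eqref{NLS}, Zhu and Yang \cite{ZY} derived \eqref{ode} formally by the method of Karpman and Solov'ev \cite{KS}, and they observed fractal scattering numerically when $a>1$. For $a$ close to $1$, Zhu, Haberman and Yang \cite{ZHY1,ZHY2} obtained a separatrix map by asymptotic methods and analyzed it. The system \eqref{ode} and the role of the threshold $a=1$ are due to these authors. We know of no earlier proof of chaotic scattering, either for \eqref{NLS} or for \eqref{ode}.

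On the rigorous side, Holmer and Lin \cite{HL} described the slow interaction of two equal solitons of the cubic equation for even and for odd data. They identified the upper bound on their Lyapunov functional as the main obstacle to removing the symmetry. Nguyen \cite{Ng} constructed two-solitons at logarithmic distance. Fast collisions are treated in \cite{AFS}, and the collision of a large soliton with a small one in \cite{Per}. Collisions of nearly equal solitons were described by Martel and Merle \cite{MM11} for the quartic KdV equation, and by Pilod and Valet \cite{PV} for the Zakharov--Kuznetsov equation. In these works and in \cite{Mou}, the solitons meet at most once.

\begin{notation}
We write $\la g_1,g_2\ra=\operatorname{Re}\int g_1\bar g_2$ and $\|\cdot\|=\|\cdot\|_{H^1}$. The real differential of $f$ is $f'$; it is a symmetric matrix. When $j\in\{1,2\}$ labels a soliton, $j^*=3-j$ labels the other one. The symbol $0^k$ denotes a string of $k$ zeros. Implicit constants never depend on $v$.
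\end{notation}

\subsection{Outline of the proof}
Section \ref{s:back} collects standard facts on sums of two solitons. Section \ref{s:ode} treats the reduced system. It has solutions that collapse, meaning $y\to-\infty$, and we blow up this singularity as McGehee \cite{McG} did for triple collision. The idea that near-collisions produce large velocities and symbolic dynamics comes from celestial mechanics \cite{McG,Dev}. Two observations make the argument non-perturbative. One is an exact monotonicity formula, \eqref{J}, whose sign is that of $1-a$. The other is a count: on the two sides of a collapsing solution, the numbers of zeros of $\dot\theta$ differ by exactly one. A shooting argument then produces every itinerary, with no Melnikov integral and no transversality estimate.

Section \ref{s:energy} proves Theorem \ref{reduction}. The energy functional belongs to the family introduced in \cite{MMT} and used in \cite{HL,Ng,Mou}. It contains the full conserved action, and only the remainder is localized. As a result, the plain sum of two solitons is an adequate approximation. Section \ref{s:proof} proves Theorems \ref{main} and \ref{identical}, and the Appendix studies the set $\mathcal A$.

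\section{Background}\label{s:back}

The implicit function theorem, in a space of even functions with an exponential weight, gives for $|\omega-1|+|\xi|$ small
\begin{equation}\label{decay}
|\partial_\p^\alpha\partial_x^l\sol(\p)(x)|\lesssim e^{-\frac9{10}|x-x_0|},\qquad|\alpha|+l\le3 .
\end{equation}
By (H1), $f(u)=O(|u|^3)$ and $f'(u)=O(|u|^2)$ near $0$. From $\phi'^2=\phi^2-F(\phi^2)$ and $f(\phi)=\phi-\phi''$ we obtain
\begin{equation}\label{tail}
|\phi(x)-Ae^{-|x|}|+|\phi'(x)+A\operatorname{sgn}(x)e^{-|x|}|\lesssim e^{-2|x|},\qquad\int f(\phi)e^{\pm x}\,dx=2A .
\end{equation}
For every $\p$,
\begin{equation}\label{free}
iX(\p)\cdot\partial_\p\sol+\partial_x^2\sol+f(\sol)=0 .
\end{equation}
Given $\p_1$ and $\p_2$, we set $R_j=\sol(\p_j)$, $R=R_1+R_2$, $G=f(R)-f(R_1)-f(R_2)$ and
\[
z=x_2-x_1,\qquad\Theta=\gamma_2-\gamma_1,\qquad\nu=\sum_j\big(|\omega_j-1|+|\xi_j|\big),\qquad\delta=e^{-3z/4}.
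\]
We always take $z$ large and $\nu$ small. By \eqref{decay}, the product of any derivative of $R_1$ with any derivative of $R_2$, of the orders listed there, is $O(\delta)$ in $L^1\cap L^\infty$.

\begin{lemma}\label{interaction}
We have $\|G\|_{L^2}\lesssim\delta$ and
\begin{align*}
\la G,iR_j\ra&=-(-1)^j\,2A^2e^{-z}\sin\Theta+O(\nu\delta+\delta^2),\\
\la G,\partial_xR_j\ra&=(-1)^j\,2A^2e^{-z}\cos\Theta+O(\nu\delta+\delta^2).
\end{align*}
\end{lemma}

\begin{proof}
The first bound follows from $|G|\lesssim|R_1||R_2|$. Take $j=1$, the other case being symmetric. By (H1), $|G-f'(R_1)R_2|\lesssim|R_1||R_2|^2$, and this error contributes $O(\delta^2)$. Since $f'(R_1)iR_1=if(R_1)$ and $f'(R_1)\partial_xR_1=\partial_xf(R_1)$, the main terms are $\la if(R_1),R_2\ra$ and $-\la f(R_1),\partial_xR_2\ra$. Replacing each $(\omega_j,\xi_j)$ by $(1,0)$ costs $O(\nu\delta)$. Finally, by \eqref{tail}, both $\int f(\phi)\phi(\cdot-z)$ and $\int f(\phi)\phi'(\cdot-z)$ equal $2A^2e^{-z}+O(e^{-2z})$.
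\end{proof}

Let $\mathcal S=E+Q$, and write $\partial_k\sol$, $1\le k\le4$, for the derivatives with respect to the components of $\p$.

\begin{lemma}\label{modulation}
Suppose that $\nu$, $1/z$ and $\eta=\|u-\sol(\p_1^0)-\sol(\p_2^0)\|$ are small, where $\nu$ and $z$ refer to $\p_1^0,\p_2^0$. There are locally unique $\p_1,\p_2$ such that $r=u-R$ satisfies
\begin{equation}\label{orth}
\la r,i\partial_k\sol(\p_j)\ra=0,\qquad j=1,2,\quad1\le k\le4,
\end{equation}
and $\|r\|+\sum_j|\p_j-\p_j^0|\lesssim\eta$. Along a solution of \eqref{NLS}, the parameters are $C^1$ in time. Moreover,
\begin{equation}\label{coer}
\la\mathcal S''(R)r,r\ra\gtrsim\|r\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
At $(\omega,\xi)=(1,0)$, the only nonzero entries of the matrix $\la i\partial_k\sol,\partial_l\sol\ra$ are $\pm q'(1)$ for the pair $(\gamma,\omega)$ and $\pm q(1)$ for the pair $(x_0,\xi)$. So it is invertible. The pairings between different solitons are $O(\delta)$, and the implicit function theorem gives the decomposition. Under (H3) one has the classical inequality \cite{Wei,GSS}
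\[
\la\mathcal S''(\phi)g,g\ra\ge c\|g\|^2-C\big(\la g,\phi\ra^2+\la g,x\phi\ra^2+\la g,i\partial_\omega\phi\ra^2\big).
\]
Apply it to $e^{-i\gamma_j}(\eta_jr)(\cdot+x_j)$, where $\eta_1^2+\eta_2^2=1$, $|\eta_j'|\lesssim1/z$, and $\eta_j=1$ on $|x-x_j|\le z/3$. Summing over $j$ and using \eqref{orth} gives \eqref{coer}, because all the errors are $O((\nu+1/z)\|r\|^2)$.
\end{proof}

\section{The reduced system}\label{s:ode}

The contraction principle, applied to the integral form of \eqref{ode}--\eqref{odein}, shows that the incoming solution exists and is unique. It is analytic in $\theta_0$, and the quantities in \eqref{odein} are $O(e^\tau)$ for $\tau\le\tau_-$, with constants depending only on $a$. The energy
\[
H=\frac12\dot y^2-\frac1{2a}\dot\theta^2-e^{-y}\cos\theta
\]
is conserved, and it equals $\frac12(1-\mu^2/a)$ for the incoming solution.

\subsection{Escape, collapse and a monotone quantity}
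Put $\rho=e^{y/2}$, $U=\rho\dot y$ and $W=\rho\dot\theta$, and let a prime denote $d/ds=\rho\,d/d\tau$. Then
\begin{equation}\label{mcg}
\theta'=W,\qquad U'=\tfrac12U^2-\cos\theta,\qquad W'=a\sin\theta+\tfrac12UW .
\end{equation}
The function $h=\frac12U^2-\frac1{2a}W^2-\cos\theta$ satisfies
\begin{equation}\label{h}
h=H\rho^2,\qquad h'=Uh,\qquad U'=\frac{W^2}{2a}+h .
\end{equation}
The system is invariant under $\theta\mapsto\theta+2\pi$, under the reflection $(\theta,W)\mapsto(-\theta,-W)$, and under the time reversal $(s,U,W)\mapsto(-s,-U,-W)$. In the coordinates $(\theta,U,W)$, its equilibria are
\[
\cc_k=(2\pi k,-\sqrt2,0),\qquad\ee_k=(2\pi k,\sqrt2,0),\qquad k\in\Z .
\]
A solution \emph{collapses} if it converges to some $\cc_k$, and it \emph{escapes} if $U>\sqrt2$ at some time.

The lines $\{\sin\theta=W=0\}$ are invariant. On any other orbit the zeros of $W$ are simple. We call them \emph{turning points}, and we call a maximal time interval without turning points a \emph{leg}. The values $\theta\in2\pi\Z$ are called \emph{tops}. If $H<0$, then \eqref{h} gives
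\begin{equation}\label{turning}
\cos\theta>0\quad\text{and}\quad y\le-\ln|H|\qquad\text{at every turning point.}
\end{equation}

\begin{lemma}\label{escape}
If $U>\sqrt2$ at some time, the solution exists for all later $\tau$, and $(\dot y,\dot\theta)$ converges exponentially to a limit $(V_+,\Omega_+)$. We have $V_+^2-\Omega_+^2/a=2H$ and $V_+\ge(U^2-2)^{1/2}/\rho$, the right side being evaluated at that time. If $H\le0$, there is no later turning point. Escape is an open condition on the data, and $V_+$ and $\Omega_+$ are continuous.
\end{lemma}

\begin{proof}
While $\dot y>0$, the quantity $\dot y^2-2e^{-y}=(U^2-2)/\rho^2$ is nondecreasing. So $\dot y$ stays above its positive square root, and $e^{-y}$ decays exponentially, locally uniformly in the data. If $H\le0$, then $\dot\theta^2/a\ge\dot y^2-2e^{-y}>0$.
\end{proof}

On each leg we define $J=|\dot\theta|^{1/a}\big(\dot y+e^{-y}\sin\theta/\dot\theta\big)$. Differentiating with \eqref{ode}, all terms but one cancel:
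\begin{equation}\label{J}
\dot J=(1-a)\,|\dot\theta|^{1/a-2}e^{-2y}\sin^2\theta .
\end{equation}

\begin{remark}\label{sharp}
If $a<1$, then $J$ extends continuously by $0$ to the turning points and is strictly increasing. If $a=1$, then $\dot y\dot\theta+e^{-y}\sin\theta$ is conserved and equals $\ddot\theta$ at the turning points. In both cases there is at most one turning point. If $\mu^2\le a$, then $H\ge0$ and $U=2\dot\rho$ is nondecreasing, so the distance never decreases after it has begun to increase.
\end{remark}

\begin{lemma}\label{legs}
Let $a>1$ and $H<0$, and consider a leg.
\begin{enumerate}
\item[(i)] Either it ends at a turning point, or the solution collapses, or $|\theta|\to\infty$.
\item[(ii)] If $|\theta|\to\infty$, then $J>0$ on the leg. Moreover, $\inf J=V_+|\Omega_+|^{1/a}$ if the solution escapes, and $\inf J=0$ if it does not.
\item[(iii)] If the leg joins two turning points and crosses $m$ tops, then $\max y\ge D_1(m)$ on it, where $D_1$ depends only on $a$ and $H$, and $D_1(m)\to\infty$ as $m\to\infty$.
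\end{enumerate}
\end{lemma}

\begin{proof}
By reflection we may assume $W>0$.

\step{1}{Proof of (i)} Since $h<0$, we have $U^2\le2+W^2/a$, and so
\begin{equation}\label{Wbound}
\Big|\frac{d(W^2)}{d\theta}\Big|=|2a\sin\theta+UW|\lesssim1+W^2 .
\end{equation}
Suppose that the leg does not end at a turning point and that $\theta$ has a finite limit. Then the forward orbit is bounded. On its limit set $\theta$ is constant, so $W=\sin\theta=0$, and $h\le0$ gives $\cos\theta=1$. The equation $U'=\frac12U^2-1+o(1)$ forces $U\to\pm\sqrt2$. The plus sign is impossible, because $h'=Uh$ would make $h$ unbounded.

\step{2}{A bound on the number of turns} Put
\[
\kappa=UW+\sin\theta,\qquad\Lambda=W^2+(2a-1)\cos\theta .
\]
Then $J=\dot\theta^{1+1/a}\kappa/W^2$, and \eqref{mcg} gives
\[
\frac{d\Lambda}{d\theta}=\kappa,\qquad\kappa'=U\kappa+(a-1)U\sin\theta .
\]
By \eqref{J}, $J$ is strictly decreasing. So $\kappa$ changes sign at most once, from positive to negative.

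We claim that a piece of the leg on which $\kappa$ has a constant sign and $\Lambda\le\Lambda_0$ crosses at most $m_0(\Lambda_0)$ tops. Between two tops the orbit meets $\cos\theta=-1$, where $W^2\ge2a+aU^2$. It does so, modulo $2\pi$, in a compact subset of $\{W>0\}$ that depends only on $\Lambda_0$. On no arc of an orbit of \eqref{mcg} with $W>0$ can $\kappa$ vanish identically: the equation for $\kappa'$ would give $U\equiv0$, and then $\kappa=\sin\theta$. By compactness, $\int|\kappa|\,d\theta\ge c(\Lambda_0)>0$ between consecutive tops. As $\Lambda$ is monotone with values in $[1-2a,\Lambda_0]$, the claim follows.

\step{3}{Proof of (ii)} If $\kappa\le0$ somewhere, then $\Lambda$ decreases afterwards, and the claim contradicts $\theta\to\infty$. Hence $\kappa>0$ and $J>0$. The claim then gives $\Lambda\to\infty$, so $W\to\infty$. For an escaping solution, the limit of $J$ is given by Lemma \ref{escape}. Otherwise $-1/W<U\le\sqrt2$. Then $H/\dot\theta^2=h/W^2\to-1/(2a)$, so $\dot\theta$ is bounded. Also $\kappa/W^2\to0$, and therefore $J\to0$.

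\step{4}{Proof of (iii)} Here $\kappa=\sin\theta$ is positive at the first turning point and negative at the second. So $\Lambda$ has its maximum at the zero of $\kappa$. By the claim, this maximum tends to infinity with $m$. At that point $W$ is large and $|U|\le1/W$, so $|H|\rho^2=-h$ is large.
\end{proof}

\subsection{Passage near a collapse}\label{s:collapse}
The eigenvalues of \eqref{mcg} at $\cc_0$ are $-\sqrt2$ and the two roots of $\lambda^2+\lambda/\sqrt2=a$. Thus $\cc_0$ is hyperbolic, with a one-dimensional unstable manifold. Let $\Gamma$ be the branch that leaves $\cc_0$ with $\theta,W>0$; the other branch is its reflection. By \eqref{h}, $\Gamma$ lies in $\{h=0\}$, and $U$ is strictly increasing along it. We define
\[
\mathcal A=\{a>0:\ U\le\sqrt2\text{ on all of }\Gamma\}.
\]
On $\{h=0\}$, turning points have $U^2\le2$, while crossings of tops have $U^2>2$. Hence, for $a\notin\mathcal A$, the branch $\Gamma$ has a finite number $n=n(a)$ of turning points, and $0<\theta<2\pi$ up to the last one. The next lemma is proved in the Appendix.

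\begin{lemma}\label{exceptional}
The set $\mathcal A$ has no finite accumulation point, and $\mathcal A\cap(0,\frac94]=\{1\}$. If $a>1$ and $a\notin\mathcal A$, then $n\ge1$. If $1<a\le\frac94$, then $n=1$.
\end{lemma}

\begin{lemma}\label{near}
Let $a\notin\mathcal A$, $H\ne0$ and $V_0>0$. There is a neighborhood of $\cc_0$ such that every solution of energy $H$ that meets it, off the invariant lines, either converges to $\cc_0$ or escapes with $V_+\ge V_0$. If $H<0$, it has at most $n+1$ later turning points. If $H<0$ and $\theta<0<W$ at the meeting point, then one of the following occurs.
\begin{enumerate}
\item[($\alpha$)] The solution converges to $\cc_0$, keeping $\theta<0<W$.
\item[($\beta$)] It crosses $\theta=0$, then has exactly $n$ turning points, with $0<\theta<2\pi$ up to the last one, and escapes.
\item[($\gamma$)] It has exactly $n+1$ turning points, with $-2\pi<\theta<0$ up to the last one, and escapes.
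\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small closed ball $\mathcal B$ around $\cc_0$, such that an orbit staying in $\mathcal B$ for all positive, or all negative, times converges to $\cc_0$ in that direction. In $\mathcal B$, we have $(\theta W)'>0$ whenever exactly one of $\theta$ and $W$ vanishes. So during a stay in $\mathcal B$ there is at most one zero of $\theta W$. After it $|\theta|$ increases, and the orbit leaves $\mathcal B$. An orbit that never leaves has no such zero, which gives ($\alpha$).

Now take points converging to $\cc_0$ whose orbits leave $\mathcal B$. Their exit times tend to infinity. Any limit of the exit points therefore has its backward orbit in $\mathcal B$, and lies on $\Gamma$ or on its reflection. By continuous dependence, the orbits follow this branch, in the $C^1$ sense, up to a fixed point where $U>\sqrt2$. They have exactly $n$ turning points on the way. At the end $h\to0$, so $\rho\to0$, and Lemma \ref{escape} gives $V_+\to\infty$. If $H<0$, that lemma also excludes later turning points.

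Finally, suppose that the orbit starts with $\theta<0<W$. If it leaves along $\Gamma$, the zero in $\mathcal B$ was a zero of $\theta$, and we are in case ($\beta$). If it leaves along the reflected branch, it was a zero of $W$, and we are in case ($\gamma$).
\end{proof}

\subsection{Symbolic dynamics}
In this subsection $a>1$, $a\notin\mathcal A$ and $\mu>\sqrt a$, so that $H<0$. We attach to each phase $\theta_0$ the \emph{itinerary} $(\iota_0,\iota_1,\dots)$ of its incoming solution.

On the initial leg $W>0$, and $J\to-\mu^{1/a}$ as $\tau\to-\infty$. By Lemma \ref{legs}, this leg ends at a turning point or in a collapse. We put $\iota_0=k$ if it ends at a turning point with $2\pi k<\theta<2\pi(k+1)$, and $\iota_0=k-\frac12$ if it converges to $\cc_k$. For $l\ge1$, let $\iota_l$ be the number of tops crossed on the leg that starts at the $l$-th turning point, increased by $\frac12$ if the leg ends in a collapse. The itinerary stops at an entry that is a half-integer or $\infty$.

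For $\m=(m_1,\dots,m_N)$ define the word
\[
w(\m)=(0,\ 0^{n-1},m_1,\ 0^{n-1},m_2,\ \dots,\ 0^{n-1},m_N),
\]
and define $w(\m)$ in the same way for infinite sequences.

\begin{proposition}\label{symbolic}
\begin{enumerate}
\item[(i)] For each finite sequence $\m$ of positive integers there is an open interval $I_\m$ of phases whose solutions escape and have the itinerary $(w(\m),0^{n-1},\infty)$. Moreover, $V_+(I_\m)=(0,\infty)$.
\item[(ii)] For each infinite sequence $\m$ of positive integers, some phase has the itinerary $w(\m)$. The intervals in \textup{(i)} accumulate on a Cantor set, in the sense of Theorem \textup{\ref{main}(ii)}.
\item[(iii)] For each $M$ there is $K$ with this property. Every incoming solution with an infinite itinerary $w(\m)$, $1\le m_i\le M$, is global and satisfies
\[
y\ge-K,\qquad|\dot y|+|\dot\theta|\le K,\qquad|\dot\theta|+|\ddot\theta|\ge1/K .
\]
Its $l$-th turning point occurs before the time $Kl$.
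\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Dependence on the phase} For a word $w$ of $l\ge0$ integers, let $O_w$ be the set of phases whose itinerary begins with $w$. Turning points are simple and do not occur at tops, so $O_w$ is open. Let $\vartheta\in O_w$. Continuous dependence and Lemma \ref{near} give three rules.
\begin{enumerate}
\item[(R1)] If $\iota_l(\vartheta)$ is an integer, then $\iota_l$ is constant near $\vartheta$.
\item[(R2)] If $\iota_l(\vartheta)=\infty$, then $\iota_l(\theta_0)\to\infty$ as $\theta_0\to\vartheta$.
\item[(R3)] If $\iota_l(\vartheta)=k-\frac12$, then every phase near $\vartheta$ has one of the itineraries
\[
(w,k-\tfrac12),\qquad(w,k,0^{n-1},\infty),\qquad(w,k-1,0^n,\infty).
\]
In the last two cases the solution escapes, and $V_+\to\infty$ as $\theta_0\to\vartheta$.
\end{enumerate}
We call a bounded open interval in $O_w$ \emph{full for $w$} if it has the following two properties. Near one endpoint, the \emph{fast end}, its phases have the itinerary $(w,0^{n-1},\infty)$ and escape, with $V_+\to\infty$. Near the other endpoint they have the itinerary $(w,0^n,\infty)$.

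\step{2}{Two values of $\iota_l$ produce a full interval} Let $w$ have length $l$, and let $m$ be an integer. Suppose that $\iota_l<m$ at one endpoint of a compact interval in $O_w$, and $\iota_l>m$ at the other. We show that this interval contains one that is full for $(w,m)$.

By (R1)--(R3), the disjoint sets $\{\iota_l<m\}$ and $\{\iota_l>m\}$ are closed in the interval. Choose one point in each of them, at minimal distance. Between these points $\iota_l=m$. By the rules again, $\iota_l=m-\frac12$ at the first point and $\iota_l=m+\frac12$ at the second. Rule (R3), with $k=m$ and with $k=m+1$, shows that the open interval between them is full, the first point being the fast end.

\step{3}{A full interval produces two values} Let $\mathcal I$ be full for $w$, and put $w'=(w,0^{n-1})$. Let $\mathcal I'$ be the component of $\mathcal I\cap O_{w'}$ adjacent to the fast end. Near that end, the entry that follows $w'$ is $\infty$. We show that it is $0$ near the other endpoint $\vartheta$ of $\mathcal I'$.

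If $\mathcal I'=\mathcal I$, this is part of the definition. Otherwise $\vartheta\in\mathcal I\setminus O_{w'}$. Its itinerary consists of $w$, then $j\le n-2$ zeros, then a nonzero entry. The corresponding entry is $0$ on $\mathcal I'$, so by (R1)--(R3) the nonzero entry is $\frac12$. By (R3), the phases of $\mathcal I'$ near $\vartheta$ have the itinerary $(w,0^{j+1+n},\infty)$. So the entry that follows $w'$ is $0$, as claimed.

\step{4}{Proof of (i)} The entry $\iota_0$ is finite, and $\iota_0(\theta_0+2\pi)=\iota_0(\theta_0)+1$. So Step 2 gives an interval $\mathcal I_\emptyset$ that is full for $(0)$. By Steps 3 and 2 and induction, we obtain intervals $\mathcal I_\m$, full for $w(\m)$, such that
\begin{equation}\label{nested}
\overline{\mathcal I_{(\m,m)}}\subset\mathcal I_\m\qquad\text{for every }m\ge1 .
\end{equation}
Let $\mathcal I'\subset\mathcal I_\m$ be as in Step 3. The phases of $\mathcal I'$ that escape with the itinerary $(w(\m),0^{n-1},\infty)$ form an open set, by Lemma \ref{escape}. Let $I_\m$ be its component adjacent to the fast end. At that end $V_+\to\infty$.

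By Step 3, the other endpoint $\vartheta$ of $I_\m$ lies inside $\mathcal I'$. By (R1) and (R3), it has the same itinerary as the points of $I_\m$. So its solution does not escape, and $\inf J=0$ on its last leg, by Lemma \ref{legs}(ii). For $\theta_0\in I_\m$, the quantity $V_+|\Omega_+|^{1/a}$ is bounded by the value of $J$ at any time of the last leg, and $\Omega_+^2\ge2a|H|$. By continuous dependence, $V_+\to0$ as $\theta_0\to\vartheta$. Since $V_+$ is continuous, it takes every positive value.

\step{5}{Proof of (ii)} Let $\m$ be infinite, with initial segments $\m_N$. The intervals $I_{\m_N}\subset\mathcal I_{\m_N}$ are pairwise disjoint, so their lengths tend to $0$, and a subsequence converges to a point. By \eqref{nested}, this point lies in every $\mathcal I_{\m_N}$, so it has the itinerary $w(\m)$. Different sequences give different points. Hence the closed set of phases all of whose neighborhoods contain infinitely many windows is uncountable. It therefore contains a Cantor set.

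\step{6}{Proof of (iii)} Let $\mathcal K$ be the set of phases in question. It is bounded, because $\iota_0=0$ on it and $\iota_0$ is locally bounded. It is closed by (R1)--(R3), since all its entries are integers not exceeding $M$. Compactness of $\mathcal K$ and \eqref{odein} give the required bounds up to the first turning point.

Let $\mathcal X$ be the closure, in $(\R/2\pi\Z)\times\R^2$, of the union of these orbits from their first turning points on. On each leg $\theta$ varies by at most $2\pi(M+1)$. By \eqref{Wbound}, $\mathcal X$ is compact, and it is forward invariant.

The orbits have infinitely many turning points in the future, so $\cc_0\notin\mathcal X$ by Lemma \ref{near}. Their portions between the first and the $(n+2)$-th turning points form a compact subset of $\{h<0\}$. All later points have at least $n+2$ turning points in their past. Lemma \ref{near} with time reversed now gives $\ee_0\notin\mathcal X$.

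A bounded forward orbit in $\{h=0\}$ has only equilibria in its limit set, since $U'=W^2/(2a)$ there. An orbit with $\sin\theta=W=0$ and $h<0$ converges to $\cc_0$. So $\mathcal X$ is a compact subset of $\{h<0\}$ that misses the invariant lines. As $\rho^2=h/H$, this gives global existence and the three bounds. Finally, the integral of $|\dot\theta|$ over a unit time interval is a positive continuous function of the starting point in $\mathcal X$. So the durations of the legs are bounded.
\end{proof}

\section{Energy estimate}\label{s:energy}

\subsection{Dynamics of the modulation parameters}
Suppose that $u=R+r$ is decomposed as in Lemma \ref{modulation} on a time interval, with $\nu$, $1/z$ and $\|r\|$ small. Put
\begin{gather*}
\mathcal M_j=i\big(\partial_t\p_j-X(\p_j)\big)\cdot\partial_\p\sol(\p_j),\qquad\Mod=\sum_j|\partial_t\p_j-X(\p_j)|,\\
\Psi=G+\mathcal M_1+\mathcal M_2,\qquad\mathcal N=f(R+r)-f(R).
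\end{gather*}
By \eqref{free},
\begin{equation}\label{eqr}
\begin{gathered}
\partial_tR_j=i\big(\partial_x^2R_j+f(R_j)-\mathcal M_j\big),\qquad\partial_tR=i\big(R_{xx}+f(R)-\Psi\big),\\
\partial_tr=i(r_{xx}+\mathcal N+\Psi).
\end{gathered}
\end{equation}

\begin{lemma}\label{dynamics}
For all $j$ and $k$,
\begin{equation}\label{mod}
\Mod\lesssim\delta+\|r\|^2,\qquad|\la\Psi,\partial_k\sol(\p_j)\ra|\lesssim\|r\|(\delta+\|r\|).
\end{equation}
Moreover,
\begin{equation}\label{forces}
\begin{aligned}
q'(1)\,\partial_t\omega_j&=(-1)^j\,2A^2e^{-z}\sin\Theta+O(\nu\delta+\delta^2+\|r\|^2),\\
q(1)\,\partial_t\xi_j&=-(-1)^j\,2A^2e^{-z}\cos\Theta+O(\nu\delta+\delta^2+\|r\|^2).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\partial_k\sol(\p_j)$. Differentiating \eqref{free} in the $k$-th parameter gives
\[
i\partial_tZ+Z_{xx}+f'(R_j)Z=i\big(\partial_t\p_j-X(\p_j)\big)\cdot\partial_\p Z-i\,\partial_kX\cdot\partial_\p\sol .
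\]
The last term is orthogonal to $r$. The time derivative of $\la r,iZ\ra=0$ therefore yields
\[
\la\Psi,Z\ra=-\la\mathcal N-f'(R_j)r,Z\ra+O(\Mod\,\|r\|)=O\big(\|r\|(\|r\|+\delta+\Mod)\big),
\]
where we used $|\mathcal N-f'(R_j)r|\lesssim|r|^2+|R_{j^*}||r|$. On the other hand,
\[
\la\Psi,Z\ra=\la\mathcal M_j,Z\ra+\la G,Z\ra+O(\delta\,\Mod).
\]
The matrix $\la i\partial_l\sol,\partial_k\sol\ra$ is invertible and $\|G\|_{L^2}\lesssim\delta$, so \eqref{mod} follows. It also follows that $\la\mathcal M_j,Z\ra=-\la G,Z\ra+O(\delta^2+\|r\|^2)$. Now
\[
\la\mathcal M_j,iR_j\ra=\partial_tQ(R_j)=\partial_t\,q(\omega_j),\qquad\la\mathcal M_j,\partial_xR_j\ra=\partial_tP(R_j)=\partial_t\big(q(\omega_j)\xi_j\big),
\]
and Lemma \ref{interaction} gives \eqref{forces}.
\end{proof}

\subsection{The energy functional}
Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put $\chi_2=\chi((x-x_1)/z)$, $\chi_1=1-\chi_2$ and $\beta_j=\omega_j-1+\xi_j^2$. We define
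\begin{gather*}
Q_j=\frac12\int\chi_j|r|^2,\qquad P_j=\frac12\operatorname{Im}\int\chi_j\bar rr_x,\\
\mathcal F=\mathcal S(u)-\mathcal S(R)+\sum_j(\beta_jQ_j-2\xi_jP_j).
\end{gather*}

\begin{lemma}\label{energy}
We have $c\|r\|^2-C\delta^2\le\mathcal F\le C(\|r\|^2+\delta^2)$ and
\[
|\partial_t\mathcal F|\lesssim(\nu+\delta+\|r\|)\,\Err,\qquad\Err=\|r\|\Big(\delta+\frac{\|r\|}z+\|r\|^2\Big).
\]
\end{lemma}

\begin{proof}
\step{1}{Coercivity} The soliton equation gives
\begin{equation}\label{Sprime}
\mathcal S'(R)=-\sum_j\big(\beta_jR_j+2i\xi_j\partial_xR_j\big)-G .
\end{equation}
By \eqref{orth}, $\la\mathcal S'(R),r\ra=-\la G,r\ra$. Taylor's formula and \eqref{coer} give the two-sided bound.

\step{2}{The derivative of $\mathcal F$} The quantity $\mathcal S(u)$ is conserved. By \eqref{eqr}, $\partial_t\mathcal S(R)=-\la\mathcal S'(R),i\Psi\ra$. With \eqref{Sprime} we obtain
\begin{multline}\label{dF}
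\partial_t\mathcal F=-\la G,i\Psi\ra+\sum_j\big(Q_j\partial_t\beta_j-2P_j\partial_t\xi_j\big)\\
+\sum_j\beta_j\big(\partial_tQ_j-\la R_j,i\Psi\ra\big)-2\sum_j\xi_j\big(\partial_tP_j+\la\partial_xR_j,\Psi\ra\big).
\end{multline}
Since $\la\Psi,i\Psi\ra=0$, the first term equals $-\sum_j\la i\mathcal M_j,\Psi\ra$, and $i\mathcal M_j$ is a combination of the $\partial_k\sol(\p_j)$. By \eqref{mod}, the first line of \eqref{dF} is
\[
O\big(\Mod\,\|r\|(\delta+\|r\|)\big)=O\big((\delta+\|r\|)\Err\big).
\]
It remains to show that the two brackets in the second line are $O(\Err)$.

We use the following bounds. First, $|\partial_t\chi_j|+|\partial_x\chi_j|+|\partial_x^3\chi_j|\lesssim1/z$ and $|\mathcal N|\lesssim(|R|^2+|r|^2)|r|$. Second, $|x-x_j|\ge z/3$ on the support of $\chi_{j^*}$, and $R_j-\chi_jR=\chi_{j^*}R_j-\chi_jR_{j^*}$. Hence \eqref{decay} gives
\begin{multline}\label{cut}
\|f(R_j)-\chi_jf(R)\|_{L^2}+\big\||R|^3\partial_x\chi_j\big\|_{L^2}\\
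+\big\||R|^2\big(|R_j-\chi_jR|+|\partial_xR_j-\chi_jR_x|\big)\big\|_{L^2}\lesssim\delta .
\end{multline}
The remainder $r$ solves a linear Schr\"odinger equation with a source in $C_tH^1_x$. So the computations below are justified by mollification in $x$.

\step{3}{The mass term} By \eqref{eqr} and \eqref{mod}, $\partial_tQ_j=\la\chi_jr,i\mathcal N\ra+O(\Err)$. Differentiating $\la R_j,r\ra=0$ gives
\[
-\la R_j,i\Psi\ra=\la if(R_j),r\ra+\la R_j,i\mathcal N\ra+O(\Err).
\]
Since $\bar uf(u)$ and $\bar Rf(R)$ are real, $\la\chi_ju,i\mathcal N\ra+\la\chi_jr,if(R)\ra=0$. We add the first two identities and subtract the third:
\[
\partial_tQ_j-\la R_j,i\Psi\ra=\big\la i(f(R_j)-\chi_jf(R)),r\big\ra+\la R_j-\chi_jR,i\mathcal N\ra+O(\Err).
\]
By \eqref{cut}, this is $O(\Err)$.

\step{4}{The momentum term} Integration by parts gives
\begin{align*}
\partial_tP_j&=\frac12\operatorname{Im}\int\partial_t\chi_j\,\bar rr_x+\int\partial_x\chi_j|r_x|^2-\frac14\int\partial_x^3\chi_j|r|^2-\big\la\chi_jr_x+\tfrac12r\,\partial_x\chi_j,\mathcal N+\Psi\big\ra\\
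&=-\la\chi_jr_x,\mathcal N\ra+O(\Err).
\end{align*}
Differentiating $\la i\partial_xR_j,r\ra=0$ gives
\[
\la\partial_xR_j,\Psi\ra=-\la f(R_j),r_x\ra-\la\partial_xR_j,\mathcal N\ra+O(\Err).
\]
Moreover, by \eqref{cut},
\[
\la\chi_ju_x,\mathcal N\ra+\la\chi_jr_x,f(R)\ra=-\frac12\int\partial_x\chi_j\big(F(|u|^2)-F(|R|^2)\big)=O(\Err).
\]
Adding the three identities, we find
\[
\partial_tP_j+\la\partial_xR_j,\Psi\ra=-\la f(R_j)-\chi_jf(R),r_x\ra-\la\partial_xR_j-\chi_jR_x,\mathcal N\ra+O(\Err),
\]
which is again $O(\Err)$ by \eqref{cut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
\step{1}{The bootstrap assumption} We regard all quantities as functions of $\tau=vt$. Constants may depend on $K$. The hypotheses and \eqref{odein} give $|y+\tau|\lesssim1$ for $\tau\le0$, and $y\lesssim1+\tau$ for $0\le\tau\le T$. Put
\begin{gather*}
\Delta_1=(z-L-y,\ \Theta-\theta),\\
\Delta_2=\Big(\frac{2(\xi_2-\xi_1)}v-\dot y,\ \frac{\omega_2-\omega_1}v-\dot\theta,\ \frac{\xi_1+\xi_2}v,\ \frac{\omega_1+\omega_2-2}v\Big).
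\end{gather*}
By \eqref{incoming} and Lemma \ref{modulation}, the decomposition exists near $\tau=-\infty$, and $\Delta_1$, $\Delta_2$ and $\|r\|$ decay there at some exponential rate. We work on the maximal interval $(-\infty,\tau^*)$, $\tau^*\le T$, on which $u$ exists, is decomposed, and satisfies
\begin{equation}\label{boot}
|\Delta_1|+|\Delta_2|\le v^{1/4},\qquad\|r\|\le\min(v^{5/4},1/z).
\end{equation}
On this interval $\nu\lesssim v$ and $\delta\lesssim\bar\delta:=v^{3/2}e^{-3y/4}\lesssim v^{3/2}$.

\step{2}{Estimate of the remainder} Lemma \ref{energy} gives $|\dot{\mathcal F}|\lesssim\|r\|(\bar\delta+\|r\|/z)$, and $\mathcal F\to0$ at $-\infty$. Define $B>0$ by
\[
B(\tau)^2=\bar\delta(\tau)^2+\int_{-\infty}^\tau\|r\|\Big(\bar\delta+\frac{\|r\|}z\Big).
\]
Then $\|r\|\lesssim B$. Since $\dot y$ is bounded, $\dot B\le C(\bar\delta+B/z)$. As $\tau\to-\infty$, $B$ decays exponentially, whereas $\exp(C\int_\tau z^{-1})$ grows only polynomially. Gronwall's lemma therefore gives
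\[
\|r(\tau)\|\lesssim\int_{-\infty}^\tau\bar\delta(\tau')\exp\Big(C\int_{\tau'}^\tau z^{-1}\Big)\,d\tau'.
\]
We always have $z\ge L/2$, which is large. In case (a), with $c\le1$, this gives $\int_0^\tau z^{-1}\lesssim1$. In case (b) we have $z\gtrsim1+\tau$ for $\tau\ge0$. Hence, in both cases, there is $C_1=C_1(K)\ge1$ such that
\begin{equation}\label{rbound}
\|r\|\lesssim v^{3/2}e^{3\tau/4}\quad(\tau\le0),\qquad\|r\|\lesssim v^{3/2}(1+\tau)^{C_1}\quad(\tau\ge0).
\end{equation}
We choose $\sigma$ by $\sigma(2C_1+1)=\frac18$. For small $v$ we have $T\le v^{-\sigma}$ in both cases. Since $z\lesssim L+|\tau|$, the estimate \eqref{rbound} strictly improves the bound on $r$ in \eqref{boot}.

\step{3}{Estimate of the parameters} By the choice of $L$, we have $8A^2e^{-z}/(q(1)v^2)=e^{-(z-L)}$. Lemma \ref{dynamics} and the identity $a=q(1)/(2q'(1))$ then give
\begin{equation}\label{dDelta}
|\dot\Delta_1|\lesssim|\Delta_2|+\epsilon,\qquad|\dot\Delta_2|\lesssim e^{-y}|\Delta_1|+\epsilon,\qquad\epsilon=v^{1/2}e^{-3y/4}+v^{-2}\|r\|^2 .
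\end{equation}
Here the term $(\xi_2^2-\xi_1^2)/v$ in $\dot\Theta$ is $O(|\Delta_2|)$.

For $\tau\le0$ we have $\epsilon\lesssim v^{1/2}e^{3\tau/4}$. Integrating twice from $-\infty$,
\[
|\Delta_1(\tau)|\lesssim v^{1/2}+\int_{-\infty}^\tau(1+|\tau'|)e^{\tau'}|\Delta_1(\tau')|\,d\tau'.
\]
So $|\Delta_1|\lesssim v^{1/2}$, and then $|\Delta_2|\lesssim v^{1/2}$.

For $\tau\ge0$ we have $\epsilon\lesssim v^{1/2}$. In case (a), Gronwall's lemma gives $|\Delta_1|+|\Delta_2|\lesssim v^{1/2}e^{C_2\tau}$. This is $O(v^{3/8})$ if $c\le1/(8C_2)$. In case (b), the integral of $\epsilon$ over $[0,\tau^*)$ is $O(v^{1/2})$. The function $g(\tau)=\sup_{[0,\tau]}\big(|\Delta_1|/(1+\tau')+|\Delta_2|\big)$ then satisfies
\[
g(\tau)\lesssim v^{1/2}+\int_0^\tau(1+\tau')e^{-y(\tau')}g(\tau')\,d\tau'.
\]
The kernel is integrable, so $g\lesssim v^{1/2}$ and $|\Delta_1|+|\Delta_2|\lesssim v^{1/2-\sigma}\le v^{3/8}$.

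Thus \eqref{boot} is strictly improved, and $u$ remains bounded in $H^1$. By local well-posedness and Lemma \ref{modulation}, $\tau^*=T$ and the bounds hold up to $T$. Finally, \eqref{dDelta} gives $|\dot\Delta_2|\lesssim v^{3/8}$, and \eqref{close} follows.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{identical}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the reflection symmetry of \eqref{ode}, we may assume $\mu>0$. Take the intervals $I_\m$ and the function $V_+$ of Proposition \ref{symbolic}. The intervals are disjoint modulo $2\pi$, because their itineraries differ and all begin with $\iota_0=0$. Part (ii) is contained in that proposition.

Let $I\subset I_\m$ be compact. By Lemma \ref{escape} and compactness, the solutions with $\theta_0\in I$ satisfy the hypotheses of Theorem \ref{reduction}(b) with a single $K$ and $T=v^{-\sigma}$. Each has exactly $(N+1)n$ turning points. These are simple, lie in a fixed bounded time interval, and occur at a positive distance from the tops, uniformly on $I$. Outside small neighborhoods of them $|\dot\theta|$ is bounded below, because its limits at $\pm\infty$ are nonzero.

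By \eqref{close}, $(\omega_2-\omega_1)/v$ is $C^1$-close to $\dot\theta$ as a function of $\tau$, and $\Theta$ is close to $\theta$. So $\omega_2-\omega_1$ has exactly one zero near each turning point, and no other zero. The numbers of turns between these zeros are
\[
0^{n-1},\ m_1,\ 0^{n-1},\ \dots,\ m_N,\ 0^{n-1}.
\]
Hence there are exactly $N+1$ collisions, separated by $m_1,\dots,m_N$ turns. The final speed is given by \eqref{close} and Lemma \ref{escape}. The bounds on the distance follow from \eqref{turning} and Lemma \ref{legs}(iii), with $D_0=1-\ln|H|$ and $D=D_1-1$. This proves (i).

For (iii), extend $\m$ to an infinite sequence with entries at most $M$, and take a phase with the corresponding itinerary. By Proposition \ref{symbolic}(iii), Theorem \ref{reduction}(a) applies with $T=c'\ln\frac1v$, where $c'$ depends only on $M$, $\mu$ and $F$. If $N\le c\ln\frac1v$ with $c$ small, the first $(N+1)n+1$ turning points occur before $T-1$. The bounds of the proposition make them uniformly simple and keep them uniformly away from the tops. We conclude as in (i).
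\end{proof}

\begin{proof}[Proof of Theorem \ref{identical}]
Here $H=\frac12$, so $h>0$ and $U$ is increasing. Let $0<\theta_0<2\pi$, and suppose that the solution does not escape. Then $U$ converges, and $W^2<aU^2+2a$, so the forward orbit is bounded modulo $2\pi$. On its limit set $W=h=0$ and $\sin\theta=0$, so it converges to an equilibrium. This is not an $\ee_k$, because $h'=Uh$. If it is a $\cc_k$, then $U<0$ at all times, and
\[
\Big(\frac{W^2}{2a}+\cos\theta\Big)'=\frac{UW^2}{2a}\le0 .
\]
The quantity in parentheses tends to $\cos\theta_0<1$ in the past and to $1$ in the future, a contradiction. So the solution escapes, and $V_+^2=1+\Omega_+^2/a$.

For $\theta_0=0$ we have $\theta\equiv0$, and $U$ increases from $-\infty$ to $-\sqrt2$. Lemma \ref{near} shows that $V_+\to\infty$ as $\theta_0\to0$ or $\theta_0\to2\pi$. Each escaping solution extends to nearby complex values of $\theta_0$, with $e^{-y\pm i\theta}$ decaying exponentially at both ends. Hence $\Omega_+=a\int e^{-y}\sin\theta\,d\tau$ is analytic. It is large near both endpoints, so it has finitely many zeros. Theorem \ref{reduction}(b) gives the statements about $u$.
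\end{proof}

\appendix
\section{Proof of Lemma \ref{exceptional}}

\step{1}{The first leg of $\Gamma$} On this leg we use $\theta$ as the variable. By \eqref{h},
\begin{equation}\label{scalar}
\frac{dU}{d\theta}=\frac W{2a}=\Big(\frac{U^2-2\cos\theta}{4a}\Big)^{1/2}.
\end{equation}
For $a=1$ the solution is $U_1=-\sqrt2\cos(\theta/2)$, so $\Gamma$ converges to $\ee_1$ and $1\in\mathcal A$.

Let $a\ne1$, and let $\lambda$ be the positive eigenvalue at $\cc_0$. Near $\theta=0$ we have $U+\sqrt2\sim\lambda\theta^2/(4a)$, where $\lambda/a=1/(\lambda+1/\sqrt2)$. Since $\lambda-1/\sqrt2$ has the sign of $a-1$, the difference $U-U_1$ initially has the sign of $1-a$. It keeps this sign on the leg for $0<\theta<2\pi$, because at a contact point its derivative would have the sign of $1-a$. By \eqref{scalar}, $|U-U_1|$ increases wherever $U$ and $U_1$ are both positive. Note also that a turning point ending this leg before $2\pi$ must have $\theta\in[\frac{3\pi}2,2\pi)$ and $U^2=2\cos\theta$.

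If $a<1$, then $U^2>U_1^2>2\cos\theta$ on $[\pi,2\pi)$, so there is no such turning point. As $U-U_1$ increases there, $U$ eventually exceeds $\sqrt2$. Thus $a\notin\mathcal A$.

If $a>1$, the leg cannot reach or approach $\theta=2\pi$. Indeed, $U$ would then have a limit at least $\sqrt2=U_1(2\pi)$, while $U_1-U$ would be positive and increasing. So the leg ends at a turning point $\theta_1\in[\frac{3\pi}2,2\pi)$. In particular $n\ge1$ whenever $a\notin\mathcal A$.

\step{2}{The range $1<a\le\frac94$} On $(0,\pi)$ we have $U<U_1<0$, so $U^2-2\cos\theta>2\sin^2(\theta/2)$. On $(\pi,\frac{3\pi}2)$ we have $U^2-2\cos\theta\ge2\cos^2\theta$. Integrating \eqref{scalar},
\[
U(\theta_1)>-\sqrt2+\frac3{\sqrt{2a}}\ge0 .
\]
The second leg lies in the sheet $\{h=0,\ W<0\}$, which is a graph over $(\theta,U)$. So does the time reversal of the first leg, which is the only orbit in $\{h=0\}$ that tends to $\ee_0$ from $\theta>0$. At $\theta_1$ the second leg has the larger value of $U$. This persists, since orbits do not cross.

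A turning point ending the second leg in $(0,2\pi)$ would have $\theta\in(0,\frac\pi2]$ and $U^2=2\cos\theta$. But the reversed first leg has $U>\sqrt{2\cos\theta}$ on that interval. So the second leg has no such turning point, and it does not tend to $\ee_0$. It therefore crosses $\theta=0$, where $U>\sqrt2$. Hence $a\notin\mathcal A$ and $n=1$.

\step{3}{Discreteness} The complement of $\mathcal A$ is open. Let $a_0\in\mathcal A$. Then $\Gamma$ is bounded and $U$ is increasing, so $\Gamma$ converges to $\ee_0$ or $\ee_1$. In the surface $\{h=0\}$, this point and $\cc_0$ are hyperbolic saddles, and their separatrices depend analytically on $a$. For $a$ near $a_0$, let $d(a)$ be the signed distance between $\Gamma$ and the incoming separatrix, measured on a fixed transversal near the limit point. The function $d$ is analytic.

If $d(a)=0$, then $a\in\mathcal A$. If $d(a)\ne0$ and $a$ is close to $a_0$, then $\Gamma$ passes the saddle and follows an outgoing separatrix, on which $U>\sqrt2$; so $a\notin\mathcal A$. Thus $\mathcal A$ is locally the zero set of an analytic function. Its set of accumulation points is therefore open and closed in $(0,\infty)$. This set misses $(0,1)$ by Step 1, so it is empty. \qed

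\end{document}
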